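\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=2cm,top=2.5cm,right=2cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\D}{\mathcal{D}}
\newcommand{\AK}{\mathcal{A}_K}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title{De Giorgi's theorem and Hilbert's nineteenth problem for nonlocal gradients: sharp ellipticity threshold and singular minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

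\begin{document}
\maketitle

\begin{abstract}
In this paper we determine what remains of the De Giorgi--Nash--Moser theory when the classical gradient is replaced by the Riesz $s$-fractional gradient or by its finite-horizon version. We consider scalar equations in divergence form with measurable symmetric coefficients $K^{-1}I\le A\le KI$. In the plane, all solutions are locally bounded if and only if $K<1/(1-s)$, and then the optimal H\"older exponent is $1/K-(1-s)$. In every dimension $n\ge2$ there are unbounded solutions when $K\ge 1/(1-s)$, and the best integrability exponent valid for all $K$ is $2/(1-s)$. For the Riesz gradient, Harnack's inequality fails for every $K>1$. We also show that the scalar case of Hilbert's nineteenth problem, for smooth integrands, has a negative answer in high dimension: there is a smooth, uniformly elliptic matrix $A(u)$ such that $\int A(u)D^su\cdot D^su$ has an explicit discontinuous minimizer. The main tool is the nonlocal Fundamental Theorem of Calculus of Bellido, Cueto and Mora-Corral, used to pass between nonlocal and local equations in both directions.
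\end{abstract}

\noindent{\bf 2020 MSC:} Primary: 35R11, 35B65, 49N60. Secondary: 26A33, 30C62, 74A70.

\section{Introduction}

The regularity theory of scalar variational problems rests on the theorem of De Giorgi, Nash and Moser: solutions of $\diver(A\nabla u)=0$ are H\"older continuous, and satisfy Harnack's inequality if nonnegative, as soon as $A$ is bounded, measurable and uniformly elliptic (see, e.g., \cite[Ch.\ 8]{GT}). Its nonlinear versions give the continuity of minimizers of $\int W(x,u,\nabla u)$ under mere growth conditions \cite{GG}, and their smoothness for smooth, uniformly elliptic integrands, which is the subject of Hilbert's nineteenth problem. The continuity and Harnack theorems have been extended to nonlocal energies written as double integrals of the differences $u(x)-u(y)$ \cite{Kas,DKP,Coz}.

A second family of nonlocal models is built on operators of gradient type. For $0<s<1$, the Riesz fractional gradient is
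\begin{equation}\label{eq:Ds}
 D^su(x)=c_{n,s}\int_{\Rn}\frac{u(x)-u(y)}{|x-y|^{n+s}}\,\frac{x-y}{|x-y|}\,dy .
\end{equation}
Its use in partial differential equations starts with Shieh and Spector \cite{SS1,SS2}. With a view to Continuum Mechanics, Bellido, Cueto and Mora-Corral \cite{BCM} restricted the interactions to a horizon $\delta>0$ by means of a cut-off function $w_\delta$:
\begin{equation}\label{eq:Dsd}
 D^s_\delta u(x)=c_{n,s}\int_{B(x,\delta)}\frac{u(x)-u(y)}{|x-y|^{n+s}}\,\frac{x-y}{|x-y|}\,w_\delta(x-y)\,dy .
\end{equation}
Writing $\D$ for either operator, the basic linear equation is
\begin{equation}\label{eq:main}
 \int_{\Rn}A(x)\,\D u\cdot\D\f\,dx=0\qquad\text{for all }\f\in C_c^\infty(\Omega),
\end{equation}
and the basic functionals are $\int W(x,u,\D u)\,dx$. Existence of solutions and minimizers is established in \cite{SS1,SS2,BCM}.

Much less is known about regularity. For the Riesz gradient, Schikorra, Shieh and Spector obtained an $L^p$ theory for VMO coefficients \cite{SSS1} and H\"older estimates for the $p$-Laplace equation \cite{SSS2}. The methods of \cite{Kas,DKP,Coz} do not apply to \eqref{eq:main}: Lo and Rodrigues \cite{LR} showed that, when its bilinear form is rewritten with a two-point kernel, this kernel need not be nonnegative. To our knowledge, the validity of De Giorgi's theorem for \eqref{eq:main} with measurable coefficients has been open since the equation was introduced in \cite{SS1}, and so has the regularity of scalar minimizers when $W$ depends on $u$. We refer to \cite{SS2} for a discussion of open problems in this theory.

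In this paper we answer both questions in the negative, and locate the exact point at which the linear theory breaks down in the plane. Let $n\ge2$ and let $A$ be symmetric with $K^{-1}I\le A\le KI$. The classical and nonlocal statements compare as follows.
\begin{itemize}
\item Local boundedness. Classical solutions are bounded for every $K$. For each $K\ge1/(1-s)$, equation \eqref{eq:main} can have unbounded solutions of finite energy. In the plane, all solutions are locally bounded for every smaller $K$ (Corollary \ref{co:sharp}).

\item H\"older continuity in the plane. The optimal classical exponent is $1/K$ \cite{PS}. The optimal nonlocal exponent is $1/K-(1-s)$, whenever this number is positive.

\item Integrability. Every solution of \eqref{eq:main} is in $L^{2/(1-s)}_{\loc}$, in every dimension, and no larger exponent works for all $K$.

\item Harnack's inequality. For the Riesz gradient it fails for every $K>1$, even for smooth coefficients and solutions that are nonnegative in all of $\Rn$ (Proposition \ref{pr:Harnack}).

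\item Minimizers. If $n$ is large, there is a smooth, bounded and uniformly elliptic matrix $A(t)$, $t\in\R$, for which the discontinuous function
\[
 u_*(y,z)=\frac{|y|^2-|z|^2}{|y|^2+|z|^2}
\]
minimizes $\int A(u)D^su\cdot D^su$ under compactly supported perturbations (Theorem \ref{th:min}). It is also the unique minimizer of a smooth functional of the class studied in \cite{BCM}, on a bounded domain (Theorem \ref{th:mindelta}).
\end{itemize}

The idea that we take from \cite{BCM} is the following. A nonlocal gradient is a classical gradient, $\D u=\nabla(Q*u)$. The kernel $Q$ has a positive Fourier transform, so it can be inverted, and $u$ is recovered from $\D u$ through a kernel which is smooth away from the origin and has the singularity of the Riesz case. In \cite{BCM} this yields embeddings. Here it shows that $Q*u$ solves a classical equation and that returning to $u$ costs $1-s$ derivatives. The passage from $u$ to $Q*u$ has been used before, for regularity in \cite{SSS2} and for lower semicontinuity in \cite{KS,CKS}, and our positive results are a direct combination of it with classical estimates.

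Most of the work lies in the opposite direction. We insert a local singularity into a smooth nonlocal solution without changing the equation or the ellipticity constant. The singularity is a perturbation of the radial stretching behind the examples of Meyers \cite{Mey} and of \cite{PS}. The perturbation is needed at the endpoint $K=1/(1-s)$, where the radial stretching itself leads to a bounded function. For minimizers, the model is the example of Giusti and Miranda \cite{GM} for systems, in which the coefficients depend on a $0$-homogeneous solution. We use the symmetry of the Simons cone \cite{BDG}, and prove minimality with Hardy's inequality, as J\"ager and Kaul did for the equator map \cite{JK}.

Two points are not settled here. For $n\ge3$ we do not find the exact threshold in $K$; it is tied to the optimal classical H\"older exponent, for which we refer to \cite{Gue}. We also do not know the least dimension in which singular minimizers exist.

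The paper is organized as follows. Section \ref{se:not} contains the notation and the facts from \cite{BCM} that we need. Section \ref{se:transfer} relates nonlocal and local equations. The positive results are proved in Section \ref{se:reg} and the linear counterexamples in Section \ref{se:counter}. Section \ref{se:min} is devoted to the discontinuous minimizer, and uses a computation deferred to Appendix \ref{se:app}.

\section{Notation}\label{se:not}

\subsection{General notation}

Throughout, $n\ge2$, $0<s<1$, $\delta>0$, $K>1$ and
\[
 \beta:=1-s .
\]
Unless otherwise stated, $\Omega$ is a bounded open set containing the origin. We write $H^s$ for $H^{s,2}(\Rn)$. The class $\AK$ consists of the measurable symmetric matrix fields $A$ on $\Rn$ with $K^{-1}I\le A\le KI$ a.e. The convolution of two vector fields includes their scalar product. The letters $c,C$ denote positive constants that may change from line to line.

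We use the Fourier transform $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. For $0<\alpha<n$, the Riesz kernel $I_\alpha$ is the multiple of $|x|^{\alpha-n}$ with $\hat I_\alpha=|2\pi\xi|^{-\alpha}$.

\subsection{Nonlocal gradients}

The constant in \eqref{eq:Ds} is such that $D^su=I_\beta*\nabla u$. The kernel of the fractional Fundamental Theorem of Calculus is $V^s(x)=c_{n,-s}\,x/|x|^{n+1-s}$. For $\psi\in H^1(\Rn)$ with compact support one has, a.e.,
\begin{equation}\label{eq:hyper}
 V^s*\nabla\psi(x)=(-\Delta)^{\beta/2}\psi(x)=c\int_{\Rn}\frac{\psi(x)-\psi(y)}{|x-y|^{n+\beta}}\,dy,\qquad c>0 .
\end{equation}
In \eqref{eq:Dsd}, the function $w_\delta\in C_c^\infty(B(0,\delta))$ is nonnegative, radially decreasing and equal to $1$ near the origin. The next statement gathers Lemma 4.2, Propositions 4.3, 5.2 and 5.5, Theorems 4.5 and 5.9, and the proof of Proposition 3.5 of \cite{BCM}.

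\begin{prop}\label{pr:BCM}
The following hold for all $u\in C_c^\infty(\Rn)$.
\begin{enumerate}[a)]
\item $D^s_\delta u=Q^s_\delta*\nabla u$, where $Q^s_\delta\in L^1(\Rn)$ is nonnegative, radial and supported in $B(0,\delta)$. Moreover, $\hat Q^s_\delta$ is continuous and positive, and $|2\pi\xi|^\beta\hat Q^s_\delta(\xi)\to1$ as $|\xi|\to\infty$.
\item $u=V^s_\delta*D^s_\delta u$, where $V^s_\delta\in C^\infty(\Rn\setminus\{0\},\Rn)$ has Fourier transform $-i\xi/(2\pi|\xi|^2\hat Q^s_\delta)$. The difference $V^s_\delta-V^s$ is bounded and Lipschitz.
\item $D^s_\delta u=D^su+Z*u$, where $Z(x)=c_{n,s}(1-w_\delta(x))\,x/|x|^{n+s+1}$.
\end{enumerate}
\end{prop}

From now on, $(\D,Q,V)$ is either $(D^s,I_\beta,V^s)$ or $(D^s_\delta,Q^s_\delta,V^s_\delta)$. In both cases $\D$ is the Fourier multiplier $2\pi i\xi\,\hat Q(\xi)$. It maps $H^s$ into $L^2$, and $\D u$ is curl free.

\begin{defi}
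Given $A\in\AK$, a \emph{solution} is a function $u\in H^s$ satisfying \eqref{eq:main}.
\end{defi}

\section{From nonlocal to local equations, and back}\label{se:transfer}

In this section we derive three consequences of the nonlocal Fundamental Theorem of Calculus. The first one is a version of it with a kernel of arbitrarily small support.

\begin{lem}\label{le:FTC}
For each $\varrho>0$ there are a vector field $U$ supported in $B(0,\varrho)$, with
\begin{equation}\label{eq:U}
 |U(x)|\le C|x|^{s-n},\qquad|\nabla U(x)|\le C|x|^{s-n-1},
\end{equation}
and a smooth function $R$, which together with all its derivatives is in $L^1\cap L^\infty$, such that
\begin{equation}\label{eq:FTC}
 u=U*\D u+R*u\qquad\text{for all }u\in H^s .
\end{equation}
\end{lem}

\begin{proof}
By density, we may assume $u\in C_c^\infty(\Rn)$. Let $\eta\in C_c^\infty(B(0,\varrho))$ equal $1$ near $0$, and set $U=\eta V^s_\delta$. Proposition \ref{pr:BCM} gives \eqref{eq:U} and
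\[
 u=U*D^s_\delta u+R_0*u,\qquad R_0=\diver\big(Q^s_\delta*((1-\eta)V^s_\delta)\big).
\]
The function $R_0$ is smooth, since $(1-\eta)V^s_\delta$ is smooth and $Q^s_\delta$ has compact support. The identity shows that $R_0*u$ vanishes at distance greater than $\delta+\varrho$ from $\supp u$, so $R_0$ has compact support. We take $R=R_0$ if $\D=D^s_\delta$, and $R=R_0+U*Z$ if $\D=D^s$.
\end{proof}

\begin{lem}\label{le:div}
Let $\sigma\in L^2(\Rn,\Rn)$.
\begin{enumerate}[a)]
\item If $\int\sigma\cdot\D\f=0$ for all $\f\in C_c^\infty(\Omega)$, then $\diver\sigma\in C^\infty(\Omega)$.
\item If $\diver\sigma=0$ in $\Rn$, then $\int\sigma\cdot\D\f=0$ for all $\f\in C_c^\infty(\Rn)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part b) follows from Plancherel's theorem. For a), fix $\varrho>0$ and let $\psi\in C_c^\infty(\Omega)$ be supported at distance greater than $\varrho$ from $\partial\Omega$. Then $\f=U*\nabla\psi$ is in $C_c^\infty(\Omega)$. As convolutions commute, \eqref{eq:FTC} gives
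\[
 \D\f=\nabla(U*\D\psi)=\nabla\psi-\nabla R*\psi .
\]
Hence $\int\sigma\cdot\nabla\psi=\int\sigma\cdot(\nabla R*\psi)=\int h\psi$, where $h(y)=\int\sigma(x)\cdot\nabla R(x-y)\,dx$ is smooth and does not depend on $\psi$. Since $\varrho$ is arbitrary, a) follows.
\end{proof}

\begin{lem}\label{le:lift}
Let $\psi\in H^1(\Rn)$ have compact support. Then $u=V*\nabla\psi$ is in $H^s$ and $\D u=\nabla\psi$. Moreover, $u-(-\Delta)^{\beta/2}\psi$ is bounded and Lipschitz.
\end{lem}

\begin{proof}
We have $\hat u=\hat\psi/\hat Q$ and $0<1/\hat Q\le C(1+|\xi|)^\beta$, which gives the first two claims. The last one follows from \eqref{eq:hyper}, because $V-V^s$ is bounded and Lipschitz and $\nabla\psi\in L^1$.
\end{proof}

\section{H\"older continuity and integrability of solutions}\label{se:reg}

In this section we transfer the classical estimates to \eqref{eq:main}. We say that $\gamma\in(0,1)$ is a \emph{De Giorgi exponent} for $A$ if there is $C$ such that, for every ball $B(x,r_0)$ and every $w\in H^1(B(x,r_0))$ with $\diver(A\nabla w)=0$,
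\begin{equation}\label{eq:DG}
 \int_{B(x,r)}|\nabla w|^2\le C\Big(\frac r{r_0}\Big)^{n-2+2\gamma}\int_{B(x,r_0)}|\nabla w|^2,\qquad0<r\le r_0 .
\end{equation}
De Giorgi's theorem \cite[Th.\ 8.22]{GT}, together with the inequalities of Caccioppoli and Poincar\'e, provides such an exponent depending only on $n$ and $K$.

In the plane one can take $\gamma=1/K$ \cite{PS}. We recall the short argument. If $\nu$ and $T$ are the unit normal and tangent to a circle, then
\[
 A\xi\cdot\xi=\frac{(A\xi\cdot\nu)^2+(\xi\cdot T)^2\det A}{A\nu\cdot\nu}\ge\frac{(A\xi\cdot\nu)^2+(\xi\cdot T)^2}K .
\]
Set $\Phi(r)=\int_{B(x,r)}A\nabla w\cdot\nabla w$, and let $\bar w$ be the mean of $w$ on $\partial B(x,r)$. Wirtinger's inequality gives, for a.e.\ $r$,
\[
 \Phi(r)=\int_{\partial B(x,r)}(w-\bar w)\,A\nabla w\cdot\nu\le\frac{Kr}2\,\Phi'(r),
\]
so $r^{-2/K}\Phi(r)$ is nondecreasing.

\begin{teo}\label{th:reg}
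Let $A\in\AK$ have De Giorgi exponent $\gamma$, and let $u$ be a solution.
\begin{enumerate}[a)]
\item If $\gamma>\beta$, then $u\in C^{0,\gamma-\beta}_{\loc}(\Omega)$.
\item If $\gamma<\beta$, then $u\in L^q_{\loc}(\Omega)$ with $q=2(1-\gamma)/(\beta-\gamma)$.
\end{enumerate}
In particular, every solution is in $L^q_{\loc}(\Omega)$ for some $q=q(n,s,K)>2/\beta$.
\end{teo}

\begin{proof}
Since $\D u\in L^2$ is curl free, $\D u=\nabla v$ with $v\in H^1_{\loc}(\Rn)$. By Lemma \ref{le:div}, the function $h=\diver(A\nabla v)$ is smooth in $\Omega$. Let $x$ range over a compact subset of $\Omega$, whose distance to $\partial\Omega$ is at least $8\varrho$.

Set $r_j=2^{2-j}\varrho$ and $B_j=B(x,r_j)$. Let $w_j$ solve $\diver(A\nabla w_j)=0$ in $B_j$ with $w_j-v\in H^1_0(B_j)$. As $h$ is locally bounded, $\|\nabla(v-w_j)\|_{L^2(B_j)}\le Cr_j^{n/2}$. In $B_k$ we write
\[
 v=(v-w_k)+w_0+\sum_{j<k}(w_{j+1}-w_j),
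\]
and apply \eqref{eq:DG} to $w_0$ and to each $w_{j+1}-w_j$. This yields
\[
 \|\nabla v\|_{L^2(B_k)}\le Cr_k^{n/2}+Cr_k^{n/2-1+\gamma}\Big(1+\sum_{j<k}r_j^{1-\gamma}\Big)\le Cr_k^{n/2-1+\gamma}.
\]
Consequently,
\begin{equation}\label{eq:Morrey}
 \int_{B(x,r)}|\D u|\le Cr^{n-1+\gamma},\qquad0<r\le4\varrho .
\end{equation}
We now use \eqref{eq:FTC}, in which $R*u$ is smooth.

Suppose $\gamma>\beta$, and let $d=|x-x'|\le\varrho$. We split the integrals into dyadic annuli of radius $r$ around $x$ or $x'$. By \eqref{eq:U} and \eqref{eq:Morrey},
\[
 |U*\D u(x)-U*\D u(x')|\le C\sum_{r\le4d}r^{\gamma-\beta}+Cd\sum_{r\ge d}r^{\gamma-\beta-1}\le Cd^{\gamma-\beta}.
\]
This proves a).

Suppose $\gamma<\beta$, and let $M\in L^2(\Rn)$ be the maximal function of $|\D u|$. Following Hedberg \cite{Hed}, we split the integral at an arbitrary radius $r>0$ and obtain
\[
 |U*\D u(x)|\le Cr^sM(x)+Cr^{\gamma-\beta}.
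\]
The choice $r=M(x)^{-1/(1-\gamma)}$ gives $|U*\D u|\le CM^{(\beta-\gamma)/(1-\gamma)}$, which proves b).

The last assertion holds because a De Giorgi exponent can always be lowered, and $(1-\gamma)/(\beta-\gamma)>1/\beta$.
\end{proof}

\section{Unbounded solutions}\label{se:counter}

In this section we show that the loss of $\beta$ derivatives in Theorem \ref{th:reg} does occur.

\begin{teo}\label{th:counter}
Let $\gamma=1/K$. There are $A\in\AK$ and a solution $u$ with the following properties.
\begin{enumerate}[a)]
\item If $\gamma>\beta$, then $u$ is not $C^{0,\alpha}$ near the origin for any $\alpha>\gamma-\beta$.
\item If $\gamma=\beta$, then $u$ is bounded above in $\Rn$ and has essential limit $-\infty$ at the origin.
\item If $\gamma<\beta$, then $u$ is not in $L^q$ near the origin for any $q>2/(\beta-\gamma)$.
\end{enumerate}
\end{teo}

Together with Theorem \ref{th:reg}, this gives the main result on linear equations.

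\begin{cor}\label{co:sharp}
For both gradients $D^s$ and $D^s_\delta$, the following hold.
\begin{enumerate}[a)]
\item If $n=2$, the solutions are locally bounded in $\Omega$ for all $A\in\AK$ if and only if $K<1/(1-s)$. In that case they are in $C^{0,1/K-(1-s)}_{\loc}(\Omega)$, and this exponent is optimal.
\item If $n\ge2$ and $K\ge1/(1-s)$, some $A\in\AK$ has a solution which is not locally bounded.
\item If $n\ge2$, the solutions are in $L^q_{\loc}(\Omega)$ for all $K$ and all $A\in\AK$ if and only if $q\le2/(1-s)$.
\end{enumerate}
\end{cor}

To prove Theorem \ref{th:counter}, we construct $u$ and its flux $\sigma$ first, and choose $A$ afterwards. We cannot simply lift a local solution with Lemma \ref{le:lift} and apply Lemma \ref{le:div}\,b), because a flux in $L^2$ which is divergence free in all of $\Rn$ forces the energy to vanish. We will perturb a smooth nonlocal solution instead. This creates small errors, which have to be absorbed without increasing $K$.

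\subsection{A family of planar maps}

For $\xi,\sigma\in\Rn$ define
\[
 \Theta(\xi,\sigma)=(K+K^{-1})\,\xi\cdot\sigma-|\xi|^2-|\sigma|^2 .
\]
The following observation is standard.

\begin{lem}\label{le:matrix}
If $\xi\ne0$ and $\Theta(\xi,\sigma)\ge0$, there is a symmetric matrix $A$, depending measurably on $(\xi,\sigma)$, with $A\xi=\sigma$ and $K^{-1}I\le A\le KI$.
\end{lem}

\begin{proof}
Set $k_\pm=(K\pm K^{-1})/2$ and $\zeta=\sigma-k_+\xi$. The assumption says that $|\zeta|\le k_-|\xi|$. Take $A=k_+I+\frac{|\zeta|}{|\xi|}O$, where $O$ is the reflection exchanging $\xi/|\xi|$ and $\zeta/|\zeta|$, or the identity if these coincide or $\zeta=0$.
\end{proof}

Let $(r,\theta)$ be polar coordinates in $\R^2=\mathbb C$. For $0<r\le1$ put $\tau=\log(1/r)$ and
\[
 \ell(\tau,\theta)=-\gamma\tau-\kappa\,\frac\tau{1+\tau}+\e\,\frac\tau{(1+\tau)^2}\cos\theta,\qquad\gamma=\frac1K,\quad\kappa=\frac{1-\gamma}2,
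\]
where $\e>0$ is fixed with $\e\le\kappa/2$ and $\e^2\le(K-1)\kappa/4$. For $\lambda\in[0,1]$ define
\[
 f_\lambda(re^{i\theta})=e^{\lambda\ell-(1-\lambda)\tau}\,e^{i\theta}\quad\text{if }0<r\le1,\qquad f_\lambda=\mathrm{id}\quad\text{if }r\ge1 .
\]
Write $f_\lambda=(f^1_\lambda,f^2_\lambda)$ and $F_\lambda=f_\lambda-\mathrm{id}$. Then $F_0=0$, each $F_\lambda$ is continuous and supported in the closed unit disc, and, uniformly in $\lambda$,
\begin{equation}\label{eq:Fbounds}
 |F_\lambda|\le Cr^\gamma,\qquad|\nabla F_\lambda|\le Cr^{\gamma-1},\qquad|\partial_\lambda F_\lambda|\le C .
\end{equation}
We regard
\[
 \xi_\lambda=\nabla f^1_\lambda,\qquad\sigma_\lambda=(\partial_2f^2_\lambda,-\partial_1f^2_\lambda)
\]
as vectors in $\R^2\times\{0\}\subset\Rn$.

\begin{lem}\label{le:slack}
There is $\eta_0>0$ such that $\Theta(\xi_\lambda+a,\sigma_\lambda+b)>0$ at every point with $0<r<1$, for all $\lambda\in[0,1]$ and all $a,b\in\Rn$ with $|a|,|b|\le\eta_0$.
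\end{lem}

\begin{proof}
We have $\Theta(\xi_\lambda,\sigma_\lambda)=(K+K^{-1})\det\nabla f_\lambda-|\nabla f_\lambda|^2$. In the polar frame,
\[
 \nabla f_\lambda=J\begin{pmatrix}p_1&p_2\\0&1\end{pmatrix},\qquad J=e^{\lambda(\ell+\tau)},\qquad p=\lambda(-\partial_\tau\ell,\partial_\theta\ell)+(1-\lambda)(1,0).
\]
Hence $\Theta(\xi_\lambda,\sigma_\lambda)=J^2N(p)$, with $N(p)=(K-p_1)(p_1-\gamma)-p_2^2$.

From the definition of $\ell$,
\[
 \gamma+\frac\kappa{2(1+\tau)^2}\le-\partial_\tau\ell\le1,\qquad|\partial_\theta\ell|\le\frac\e{1+\tau}.
\]
By the choice of $\e$, it follows that $N(-\partial_\tau\ell,\partial_\theta\ell)\ge c(1+\tau)^{-2}$. Moreover, $N(1,0)>0$ and $N$ is concave. Since $J\ge c\,e^{\lambda(1-\gamma)\tau}$, we obtain
\[
 JN(p)\ge c\,e^{\lambda(1-\gamma)\tau}\Big(1-\lambda+\frac\lambda{(1+\tau)^2}\Big)\ge c,
\]
as can be seen by treating $\lambda\le1/2$ and $\lambda\ge1/2$ separately. Finally, $J\ge c$ and $|\xi_\lambda|+|\sigma_\lambda|\le CJ$. Therefore
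\[
 \Theta(\xi_\lambda+a,\sigma_\lambda+b)\ge cJ-C\eta_0J-C\eta_0^2,
\]
which is positive for small $\eta_0$.
\end{proof}

\subsection{Construction of the solution}

The singularity will be inserted into the following solution for $A=I$.

\begin{lem}\label{le:u0}
There is a smooth bounded $u_0\in H^s$, with $\D u_0$ continuous, which satisfies \eqref{eq:main} for $A=I$ and has $\D u_0(0)=e_1$.
\end{lem}

\begin{proof}
If $\D=D^s_\delta$, take $u_0\in C_c^\infty(\Rn)$ equal to $x_1/\|Q\|_{L^1}$ on $\Omega+B(0,2\delta)$. Then $\D u_0=e_1$ on the support of $\D\f$, and $\int\D\f=0$.

If $\D=D^s$, let $g\ge0$ be a smooth bump, radial about a point $Le_1$ and supported in $B(Le_1,1)$, with $L$ large. The function $I_{2s}*\partial_1g$ is in $H^s$ because $n\ge2$. Its image under $(-\Delta)^s$ is $\partial_1g$, which vanishes in $\Omega$. Its fractional gradient at $0$ is $\nabla\partial_1(I_{1+s}*g)(0)$. This vector is parallel to $e_1$ by symmetry, and it is nonzero because $\partial_1^2I_{1+s}>0$ in a cone around the $x_1$-axis. It remains to normalize.
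\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
Write $x=(x',x'')\in\R^2\times\R^{n-2}$. Choose $d>0$ such that $|\D u_0-e_1|\le\eta_0/2$ in $\{|x'|\le d,\ |x''|\le d\}$. Let $\chi\in C_c^\infty(\{|x''|<d\})$ take values in $[0,1]$ and equal $1$ near $0$. When $n=2$ there is no variable $x''$, and $\chi=1$. For $0<\varrho<d$ set
\[
 \psi^j(x)=\varrho\,F^j_{\chi(x'')}(x'/\varrho),\qquad j=1,2 .
\]
By \eqref{eq:Fbounds}, these functions are in $H^1(\Rn)$ and $|\nabla_{x''}\psi^1|\le C\varrho$. We fix $\varrho$ so that this last bound is at most $\eta_0/2$, and define
\[
 u=u_0+V*\nabla\psi^1,\qquad\sigma=\D u_0+(\partial_2\psi^2,-\partial_1\psi^2,0,\dots,0).
\]
By Lemma \ref{le:lift}, $u\in H^s$ and $\D u=\D u_0+\nabla\psi^1$. By Lemmas \ref{le:u0} and \ref{le:div}\,b), $\int\sigma\cdot\D\f=0$ for all $\f\in C_c^\infty(\Omega)$.

Outside the cylinder $\{|x'|<\varrho,\ |x''|<d\}$ we have $\sigma=\D u$ a.e., and we put $A=I$. Inside it, with $\lambda=\chi(x'')$,
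\[
 \D u=\xi_\lambda(x'/\varrho)+(\D u_0-e_1)+\nabla_{x''}\psi^1,\qquad\sigma=\sigma_\lambda(x'/\varrho)+(\D u_0-e_1).
\]
Lemmas \ref{le:slack} and \ref{le:matrix} provide $A\in\AK$ with $A\,\D u=\sigma$. Thus $u$ is a solution. By Lemma \ref{le:lift}, it remains to check a), b) and c) for
\[
 u_1:=(-\Delta)^{\beta/2}\psi^1 .
\]

\smallskip
\emph{Proof of a) and c).} Let $\zeta$ be a cut-off function equal to $1$ near $0$. Then $\psi^1=I_\beta*u_1$ differs from $I_\beta*(\zeta u_1)$ by a function which is smooth near $0$.

If $u_1$ is $C^{0,\alpha}$ near $0$, where we may assume $\alpha<s$, then $\psi^1$ is $C^{0,\alpha+\beta}$ near $0$. But $\psi^1(he_1)-\psi^1(0)\ge ch^\gamma$ for small $h>0$. Hence $\alpha\le\gamma-\beta$, which proves a).

Suppose that $u_1$ is in $L^q$ near $0$. Since $\|I_\beta(\cdot+he_1)-I_\beta\|_{L^1}=Ch^\beta$, there is a ball $B$ centred at $0$ such that
\[
 \|\psi^1(\cdot+he_1)-\psi^1\|_{L^q(B)}\le Ch^\beta\qquad\text{for small }h>0 .
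\]
On the other hand, $\psi^1(x+he_1)-\psi^1(x)\ge ch^\gamma$ whenever $\chi(x'')=1$ and $|x'|\le c_1h$, for a small fixed $c_1>0$. The same norm is therefore at least $ch^{\gamma+2/q}$. Hence $\gamma+2/q\ge\beta$, which proves c).

\smallskip
\emph{Proof of b).} Now $\gamma=\beta$. Fix $x$ with $x'\ne0$, and put $\lambda=\chi(x'')$ and $X=x'/\varrho$. In \eqref{eq:hyper}, we replace $\psi^1(y)$ by $\varrho F^1_\lambda(y'/\varrho)$. By \eqref{eq:Fbounds} the two differ by at most $C\min\{1,|x-y|\}$, so the error is bounded. Integrating in $y''$ we get
\[
 u_1(x)=O(1)+c\int_{\R^2}\frac{F^1_\lambda(X)-F^1_\lambda(Y)}{|X-Y|^{2+\beta}}\,dY,
\]
where $O(1)$ is bounded uniformly in $x$.

We use \eqref{eq:Fbounds} again. The region $|Y-X|\le|X|/2$ contributes $O(1)$ by the gradient bound. The rest of the region $|Y|\le2|X|$ contributes $O(1)$ by the bound $|F_\lambda|\le Cr^\beta$. In $|Y|>2|X|$, the term with $F^1_\lambda(X)$ is $O(1)$, and replacing the kernel by $|Y|^{-2-\beta}$ costs at most $C|X|\int_{|Y|>2|X|}|Y|^{-3}dY=C$. Thus
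\[
 u_1(x)=O(1)-c\int_{2|X|}^\infty\bar F_\lambda(r)\,\frac{dr}{r^{1+\beta}},
\]
where $\bar F_\lambda(r)$ is the mean of $F^1_\lambda$ on the circle of radius $r$.

For $b\ge0$ we have $\int_0^{2\pi}e^{b\cos\theta}\cos\theta\,d\theta\ge\pi b$. It follows that $\bar F_\lambda\ge0$, so $u_1$ is bounded above. It also follows that $\bar F_1(r)\ge c\,r^\beta\tau(1+\tau)^{-2}$ for $r\le1$. Hence, near the origin,
\[
 u_1(x)\le C-c\log\log\frac1{|x'|},
\]
and b) is proved.
\end{proof}

\subsection{Harnack's inequality}

Both gradients annihilate constants, so Theorem \ref{th:counter}\,b) already rules out Harnack's inequality when $K\ge1/(1-s)$. For the Riesz gradient it fails even in the range where solutions are continuous.

\begin{prop}\label{pr:Harnack}
Let $\D=D^s$. For every $K>1$ there are a smooth $A\in\AK$ and a solution $u\ge0$ in $\Rn$ which is smooth in $\Omega$ and vanishes at a point of $\Omega$, but not identically in $\Omega$.
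\end{prop}

\begin{proof}
Fix a nonzero $\psi\in C_c^\infty(\Omega)$ with $\psi\le0$. Let $S=\supp\psi$ and $u_1=(-\Delta)^{\beta/2}\psi$. By \eqref{eq:hyper}, $u_1>0$ outside $S$ and $u_1<0$ at the minimum points of $\psi$.

Fix also a nonzero $b\in C_c^\infty(B(e_1,1/2))$ with $b\ge0$, and a ball $B\supset\overline\Omega$. For large $L$, the function $b_L=L^sb(\cdot/L)$ vanishes near $\overline B$. The function $g_L=-(-\Delta)^sb_L$ is positive in $B$ and is $O(L^{-s})$ in every $C^k(\overline B)$. Moreover, $D^sb_L\to D^sb(0)\ne0$ uniformly in $B$ as $L\to\infty$.

Let $z\in H^s$ solve $(-\Delta)^sz=g_L$ in $B$, with $z=0$ outside $B$. By the maximum principle and the interior estimates for the fractional Laplacian (see, e.g., \cite{RO}), $z$ is smooth and positive in $B$, and $z+|D^sz|\le CL^{-s}$ on $S$. Set
\[
 \omega=\min_{\{u_1<0\}}\frac z{|u_1|}\in(0,CL^{-s}],\qquad u=b_L+z+\omega u_1 .
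\]
Then $u\ge0$ in $\Rn$, $u$ vanishes at a point of $S$, and $u>0$ in $\Omega\setminus S$.

Write $\xi=D^su$ and $\zeta=-\omega\nabla\psi$. The field $\xi+\zeta=D^s(b_L+z)$ is orthogonal to $D^s\f$ for all $\f\in C_c^\infty(\Omega)$. For large $L$ we have $|\xi|\ge c$ on $S$, so we can define
\[
 A=I+\frac{\zeta\otimes\xi+\xi\otimes\zeta}{|\xi|^2}-\frac{(\zeta\cdot\xi)\,\xi\otimes\xi}{|\xi|^4}
\]
near $S$, and $A=I$ elsewhere. This matrix is smooth and symmetric, $A\xi=\xi+\zeta$, and $|A-I|\le CL^{-s}$.
\end{proof}

\section{Existence of a discontinuous minimizer}\label{se:min}

In this final section we turn to smooth integrands. If $W$ depends only on $\D u$ and has a bounded, uniformly positive Hessian, then minimizers in $H^s$ are smooth in $\Omega$. Indeed, writing $\D u=\nabla v$, Lemma \ref{le:div} shows that $\diver\nabla W(\nabla v)$ is smooth. The classical theory then makes $v$ smooth, and \eqref{eq:FTC} does the same for $u$. We show that this conclusion is lost once $W$ depends on $u$.

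Let $m$ be the integer part of $n/2$. We write $x=(y,z)$ with $y,z\in\R^m$, plus one extra variable $x_n$ if $n$ is odd, and set
\[
 r=(|y|^2+|z|^2)^{1/2},\qquad u_*(x)=\frac{|y|^2-|z|^2}{r^2}.
\]
Given $a:\R\to\R$, define
\begin{equation}\label{eq:At}
 A(t)=\diag\big(a(t)I_m,\,a(-t)I_m\big),\qquad W(t,\xi)=A(t)\,\xi\cdot\xi,
\end{equation}
with an additional diagonal entry $1$ if $n$ is odd.

\begin{teo}\label{th:min}
For every $s\in(0,1)$ there is $n_0$ with the following property. If $n\ge n_0$, there are $c>0$ and a function $a\in C^\infty(\R)$, bounded together with its derivatives and with $\inf a>0$, such that
\begin{equation}\label{eq:min}
 \int_{\Rn}\big[W(u_*+\f,D^su_*+D^s\f)-W(u_*,D^su_*)\big]\,dx\ge c\,\|D^s\f\|_{L^2}^2
\end{equation}
for all $\f\in H^s$ with compact support. On $[-1,1]$, which is the range of $u_*$, the function $a$ is a polynomial of degree at most $2$.
\end{teo}

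The energy of $u_*$ is locally finite, and the integral in \eqref{eq:min} converges absolutely. Indeed, we will see that $|D^su_*|\le Cr^{-s}$, while $D^s\f=O(|x|^{-n-s})$ at infinity. An example with finite total energy is given in Theorem \ref{th:mindelta}.

\subsection{The Euler--Lagrange equation}

Put $\mu=(1+s)/2<1$. Fix $\vartheta\in C^\infty(\R)$, constant for large positive and for large negative $t$, with $\vartheta(t)=t$ on $[-1,1]$ and $\mu\sup|\vartheta|<1$. We look for $a$ in the form
\begin{equation}\label{eq:a}
 a=1+(\mu+b_1)\,\vartheta+b_2\,\vartheta^2 ,
\end{equation}
and use the notation
\[
 \xi_*=D^su_*,\qquad\sigma_*=A(u_*)\,\xi_*,\qquad h_*=\tfrac12A'(u_*)\,\xi_*\cdot\xi_* .
\]

\begin{lem}\label{le:EL}
We have $|\xi_*|\le C(s)\,m^{-\beta/2}r^{-s}$. Moreover, for all large $m$ there are $b_1,b_2=O(1/m)$ such that
\begin{equation}\label{eq:EL}
 \int_{\Rn}\big(\sigma_*\cdot D^s\f+h_*\f\big)\,dx=0\qquad\text{for all }\f\in C_c^\infty(\Rn).
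\end{equation}
\end{lem}

\begin{proof}
If $n$ is odd, we integrate first in $x_n$ and use that $\int D^s\f\,dx_n=(D^s\!\int\f\,dx_n,0)$. So we may assume $n=2m\ge4$. We write $t=u_*(x)$.

On the unit sphere, the Laplace--Beltrami operator acts on functions of $t$ as $4(1-t^2)\partial_t^2-4mt\,\partial_t$. Hence
\[
 Y_2=t,\qquad Y_6=t^3-\frac3{m+3}\,t
\]
are spherical harmonics of degrees $2$ and $6$. By Lemma \ref{le:hom}, with $k=\Lambda_2(0)$,
\[
 \xi_*=k\,\nabla(r^\beta t)=2k\,r^{-1-s}\big((1-\mu t)\,y,\ -(1+\mu t)\,z\big).
\]
As $k=O(m^{-\beta/2})$, the first claim follows.

Let $P(t)=a(t)(1-\mu t)$, so that $\sigma_*=2k\,r^{-1-s}\big(P(t)y,-P(-t)z\big)$. On $[-1,1]$, the odd and even parts of $P$ are
\[
 P_o=b_1t-\mu b_2t^3,\qquad P_e=1+(b_2-\mu^2-\mu b_1)\,t^2 .
\]
We have $|y|^2=r^2(1+t)/2$, $|z|^2=r^2(1-t)/2$ and $y\cdot\nabla_yt=-z\cdot\nabla_zt=1-t^2$. A direct computation then gives
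\begin{align*}
 \diver\sigma_*&=4k\,r^{-1-s}\big(mP_o+E\big),& E&=-\mu P_o-\mu tP_e+(1-t^2)P_e',\\
 h_*&=k^2r^{-2s}\big(G(t)-G(-t)\big),& G&=a'(t)(1-\mu t)^2(1+t).
\end{align*}
Both $E$ and $H:=G(t)-G(-t)$ belong to the span of $t$ and $t^3$. Their coefficients are affine functions of $(b_1,b_2)$ which do not depend on $m$.

Since $D^s\f=\nabla I_\beta*\f$, integration by parts shows that \eqref{eq:EL} is equivalent to
\[
 I_\beta*\diver\sigma_*=h_* .
\]
The boundary terms on the spheres of radius $\varrho$ are $O(\varrho^{n-1-s})$ as $\varrho\to0$ and $O(\varrho^{-2s})$ as $\varrho\to\infty$, so they disappear. Let $T_m$ be the linear map of the span of $t$ and $t^3$ that multiplies $Y_l$ by $k/\Lambda_l(-1-s)$, for $l=2,6$. By Lemma \ref{le:hom}, the equation becomes
\begin{equation}\label{eq:system}
 4m\,(b_1t-\mu b_2t^3)=T_mH-4E .
\end{equation}
By \eqref{eq:asym}, the matrix of $T_m$ in the basis $t,t^3$ stays bounded as $m\to\infty$. Thus \eqref{eq:system} is a system of two linear equations for $(b_1,b_2)$, of the form
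\[
 4m\,(b_1,-\mu b_2)=L_m(b_1,b_2)+v_m,
\]
with matrices $L_m$ and vectors $v_m$ bounded in $m$. For large $m$ it has a solution, which is $O(1/m)$.
\end{proof}

\subsection{Minimality}

We use Herbst's inequality \cite{Her}: in $\R^N$, with $N>2s$,
\[
 \big\||x|^{-s}\f\big\|_{L^2}\le2^{-s}\,\frac{\Gamma(\frac{N-2s}4)}{\Gamma(\frac{N+2s}4)}\,\big\|(-\Delta)^{s/2}\f\big\|_{L^2}.
\]
The constant is at most $1$ for large $N$. We take $N=2m$, and apply the inequality for each fixed $x_n$ if $n$ is odd. By Plancherel's theorem we obtain, for large $m$,
\begin{equation}\label{eq:Hardy}
 \|r^{-s}\f\|_{L^2}\le\|D^s\f\|_{L^2},\qquad\f\in H^s .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:min}]
Let $a$ be given by \eqref{eq:a} and Lemma \ref{le:EL}. For large $m$ we have $A\ge2c_0I$, and $A'$ and $A''$ are bounded, with constants depending only on $s$. For $t,\phi\in\R$ and $\xi,\eta\in\Rn$, Young's inequality gives
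\begin{equation}\label{eq:Taylor}
\begin{split}
 &W(t+\phi,\xi+\eta)-W(t,\xi)-2A(t)\xi\cdot\eta-\phi\,A'(t)\xi\cdot\xi\\
 &\quad=A(t+\phi)\eta\cdot\eta+2\big(A(t+\phi)-A(t)\big)\xi\cdot\eta+\big(A(t+\phi)-A(t)-\phi A'(t)\big)\xi\cdot\xi\\
 &\quad\ge c_0|\eta|^2-C(s)\,\phi^2|\xi|^2 .
\end{split}
\end{equation}
We apply this with $(t,\xi,\phi,\eta)=(u_*,\xi_*,\f,D^s\f)$ and integrate. By \eqref{eq:Hardy} and density, \eqref{eq:EL} holds for all compactly supported $\f\in H^s$, so the linear terms integrate to zero. By Lemma \ref{le:EL} and \eqref{eq:Hardy}, the left-hand side of \eqref{eq:min} is at least
\[
 \big(c_0-C(s)\,m^{-\beta}\big)\|D^s\f\|_{L^2}^2 .
\]
This proves the theorem for large $m$.
\end{proof}

We conclude with the finite-horizon version, stated in the spaces of \cite{BCM}. There, $H^{s,2,\delta}(\Omega)$ is the completion of $C_c^\infty(\Rn)$ for the norm $\|u\|_{L^2(\Omega+B(0,\delta))}+\|D^s_\delta u\|_{L^2(\Omega)}$. The set $\Omega_{-\delta}$ consists of the points of $\Omega$ at distance greater than $\delta$ from $\partial\Omega$, and $H^{s,2,\delta}_{u_*}(\Omega_{-\delta})$ is the closure of $u_*+C_c^\infty(\Omega_{-\delta})$. Note that $u_*\in H^1_{\loc}(\Rn)$, so $u_*\in H^{s,2,\delta}(\Omega)$.

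\begin{teo}\label{th:mindelta}
Let $n$ be large, depending on $s$, and let $A$ be as in Theorem \ref{th:min}. There are smooth $f:\Rn\to\R$ and $g:\Rn\to\Rn$, and a ball $\Omega$ with $0\in\Omega_{-\delta}$, such that $u_*$ is the unique minimizer in $H^{s,2,\delta}_{u_*}(\Omega_{-\delta})$ of
\[
 I(u)=\int_\Omega\Big[A(u)\big(D^s_\delta u-g(x)\big)\cdot\big(D^s_\delta u-g(x)\big)+f(x)\,\vartheta(u)\Big]\,dx .
\]
\end{teo}

\begin{proof}
Take $g=Z*u_*$ and $f=2Z*\sigma_*$. They are smooth, because $u_*$ and $\sigma_*$ are uniformly locally integrable and all derivatives of $Z$ are $O((1+|x|)^{-n-s})$. By Proposition \ref{pr:BCM}\,c), $D^s_\delta u_*-g=\xi_*$.

Let $\Omega=B(0,\delta+\varrho)$ with $0<\varrho\le1$, so that $\Omega_{-\delta}=B(0,\varrho)$. Let $\f\in C_c^\infty(B(0,\varrho))$. Then $D^s_\delta\f$ is supported in $\Omega$. Since $Z$ is odd, \eqref{eq:EL} gives
\[
 \int_\Omega\big(2\sigma_*\cdot D^s_\delta\f+2h_*\f+f\f\big)\,dx=0 .
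\]
We combine this with \eqref{eq:Taylor} and with $|\vartheta(u_*+\f)-\vartheta(u_*)-\f|\le C\f^2$, and find
\[
 I(u_*+\f)-I(u_*)\ge c_0\|D^s_\delta\f\|_{L^2}^2-C(s)\,m^{-\beta}\|D^s\f\|_{L^2}^2-C\|\f\|_{L^2}^2,
\]
where the last constant does not depend on $\varrho$.

By \eqref{eq:Hardy}, $\|\f\|_{L^2}\le\varrho^s\|D^s\f\|_{L^2}$. Consequently, $\|D^s\f\|_{L^2}\le2\|D^s_\delta\f\|_{L^2}$ as soon as $\varrho^s\|Z\|_{L^1}\le1/2$. Choosing first $m$ large and then $\varrho$ small, we obtain
\[
 I(u_*+\f)-I(u_*)\ge c\,\big(\|\f\|_{L^2}^2+\|D^s_\delta\f\|_{L^2}^2\big).
\]
As $I$ is continuous on $H^{s,2,\delta}(\Omega)$, this inequality extends to the closure, and the result follows.
\end{proof}

\appendix

\section{Riesz potentials of homogeneous functions}\label{se:app}

In this appendix we record the formulas used in Lemma \ref{le:EL}. A spherical harmonic $Y_l$ of degree $l$ is extended to $\Rn\setminus\{0\}$ as a $0$-homogeneous function, and we set
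\[
 \Lambda_l(\alpha)=2^{-\beta}\,\frac{\Gamma\big(\frac{l+n+\alpha}2\big)\,\Gamma\big(\frac{l-\alpha-\beta}2\big)}{\Gamma\big(\frac{l+n+\alpha+\beta}2\big)\,\Gamma\big(\frac{l-\alpha}2\big)} .
\]
By Stirling's formula, for fixed $l\ge2$ and $\alpha\le0$,
\begin{equation}\label{eq:asym}
 n^{\beta/2}\Lambda_l(\alpha)\ \text{ has a finite positive limit as }n\to\infty .
\end{equation}

\begin{lem}\label{le:hom}
\begin{enumerate}[a)]
\item If $-n<\alpha<-\beta$, then $I_\beta*(|x|^\alpha Y_l)=\Lambda_l(\alpha)\,|x|^{\alpha+\beta}Y_l$.
\item $D^sY_2=\Lambda_2(0)\,\nabla(|x|^\beta Y_2)$ in the sense of distributions.
\end{enumerate}
\end{lem}

\begin{proof}
For $-n<\alpha<0$, the Fourier transform of $|x|^\alpha Y_l$ is
\[
 i^{-l}\,\pi^{-\frac n2-\alpha}\,\frac{\Gamma\big(\frac{l+n+\alpha}2\big)}{\Gamma\big(\frac{l-\alpha}2\big)}\,|\xi|^{-n-\alpha}\,Y_l(\xi);
\]
see \cite[Ch.\ IV, Th.\ 4.1]{SW}. Applying this to $\alpha$ and to $\alpha+\beta$ gives a).

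For b), let $\f\in C_c^\infty(\Rn)$. By a), for $-n<\alpha<-\beta$,
\[
 \int_{\Rn}|x|^\alpha Y_2\,D^s\f\,dx=\Lambda_2(\alpha)\int_{\Rn}|x|^{\alpha+\beta}Y_2\,\nabla\f\,dx .
\]
Since $|D^s\f|\le C(1+|x|)^{-n-s}$, both sides are holomorphic in the strip $-n<\operatorname{Re}\alpha<s$. The identity therefore holds at $\alpha=0$, and this is b).
\end{proof}

\end{document}
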